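# The Onsager matrix of the Toda lattice from its microscopic dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the formula of generalized hydrodynamics for the Onsager matrix in the classical Toda lattice at thermal equilibrium. The proof covers all temperatures and pressures and the currents of all the Lax charges, and uses neither a form factor conjecture nor a hydrodynamic assumption. We first show that Moser's angle variables are exactly bilocal. As a consequence, each current is the sum of a conserved density, a bilinear operator of $T\bar T$ type, and a term whose time integral stays bounded. We then compute the Green–Kubo integral of the bilinear operator exactly. This also proves that diffusion is entirely due to quadratic fluctuations of the initial charges. Finally, we obtain the Onsager matrix at zero mean stretch, where the dressing operator is singular and the usual formula is undefined.

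## 1 Introduction

Integrable many-body systems are among the few in which one may hope to compute a transport coefficient from the equations of motion. At large scales they are described by generalized hydrodynamics (GHD) [1], in which quasiparticles of rapidity $\lambda$ and density $\rho_{\rm p}$ move at a state-dependent velocity $v^{\rm eff}$. The first correction to this ballistic motion is measured by the Onsager matrix. De Nardis, Bernard and Doyon [2] obtained a general expression for it. For classical particles, and charges with one-particle eigenvalues $h_1,h_2$, it reads

$$
\mathfrak L=\frac12\iint d\lambda\, d\mu\;\rho_{\rm p}(\lambda)\rho_{\rm p}(\mu)\,|\Delta v^{\rm eff}|\;T^{\rm dr}(\lambda,\mu)^2\;\Delta\Big[\frac{h_1^{\rm dr}}{\rho_{\rm s}}\Big]\,\Delta\Big[\frac{h_2^{\rm dr}}{\rho_{\rm s}}\Big]. \tag{1.1}
$$

Here $\Delta g=g(\lambda)-g(\mu)$, $T^{\rm dr}$ is the dressed scattering kernel and $\rho_{\rm s}$ the density of states. Their derivation rests on a conjecture for the poles of thermodynamic form factors, and is carried over from quantum to classical models by analogy.

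The formula has since been understood in other ways. Its diagonal part follows from a kinetic argument [3]. Following an idea of Prosen [4], it was recovered by expanding the currents to second order in the charges [5], and as a lower bound by projecting on quadratic charges [6]. More recently it has been argued that integrable models have no hydrodynamic noise, so that nothing else contributes [7, 8]. These arguments assume hydrodynamic properties of the dynamics. Complete proofs exist for hard rods [9], whose scattering shift is constant.

The strongest rigorous results for a Hamiltonian system with a rapidity-dependent shift concern the Toda lattice. Aggarwal proved an asymptotic scattering relation and derived the effective velocities [10]. Aggarwal and Nicoletti proved the Euler-scale form of the two-point functions and the Brownian motion of a tagged quasiparticle [11], and then the hydrodynamic limit [12]. These limit theorems require a sufficiently small density. The diffusivity of the tagged quasiparticle, also measured in [13], is the diagonal part of (1.1). The Onsager matrix itself is a correction of relative order $1/t$ to the variance of the total current, and is not given by these theorems. To our knowledge not even its finiteness has been proved for the Toda lattice.

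In this paper we establish the following, for the Toda lattice in any thermal state.

(a) An *exact identity*, valid configuration by configuration, expresses the currents through a bilinear form in densities and currents, up to a total time derivative.

(b) The *Onsager matrix exists and is given by* (1.1), including its off-diagonal part, with no restriction on the density. We obtain it in a form that remains meaningful where (1.1) does not.

(c) *The quadratic lower bound is saturated.* To leading order, the time integral of the non-conserved part of a current is a quadratic form in the initial charge densities.

Moser's linear evolution [14] and the localisation of the Lax eigenvectors are also the starting point of [10], and (a) may be seen as an exact, summed counterpart of the scattering relation proved there. The link between $T\bar T$ operators [15] and bilocal charges comes from the theory of integrable deformations [16]. The new ingredients are the identity (a), its control in the thermodynamic limit, and the exact evaluation of the resulting Green–Kubo integral.

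The plan is the following:

- In section 2 we define the model and its Onsager matrix, and study *bilocal observables*.
- In section 3 we recall the quasiparticle data, derive the *exact identity*, and deduce the Euler scale from it.
- In section 4 we state and prove the *main result*, eqs. (4.1) and (4.8).
- The appendices contain the estimates needed for the thermodynamic limit.

## 2 Conserved currents and Green–Kubo formula

Below, $C$ and $c$ are positive constants. They may depend on the state, the test functions and the exponents, but not on times, Fourier variables or system sizes.

### 2.1 The Toda lattice

The momenta $b_x$ and stretches $r_x$, $x\in\mathbb Z$, evolve by

$$
\dot r_x=b_{x+1}-b_x,\qquad \dot b_x=a_{x-1}^2-a_x^2,\qquad a_x=e^{-r_x/2}. \tag{2.1}
$$

The thermal state at pressure $P>0$ has weight $\prod_x e^{-b_x^2/2-a_x^2-Pr_x}$. All variables are independent, $b_x$ is standard Gaussian, and $a_x^2$ is Gamma distributed with shape $P$. Other temperatures follow by scaling (Remark 3 of section 4.4). The mean stretch $\nu=\mathbb E r_0=-\Gamma'(P)/\Gamma(P)$ can have either sign. The infinite dynamics is constructed in Appendix A.

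The Lax matrix $L$ is symmetric and tridiagonal, with $L_{xx}=b_x$ and $L_{x,x+1}=a_x$. It obeys $\dot L=[M,L]$, where $M_{x+1,x}=-M_{x,x+1}=a_x/2$. We write $L_I$ for its restriction to an interval $I$.

Let $\mathcal G$ be the space of smooth real functions each of whose derivatives grows at most polynomially. For $h\in\mathcal G$, the densities and currents are

$$
\mathfrak q_x(h)=h(L)_{xx},\qquad \mathfrak j_x(h)=a_{x-1}h(L)_{x-1,x},\qquad \dot{\mathfrak q}_x=\mathfrak j_x-\mathfrak j_{x+1}. \tag{2.2}
$$

For non-polynomial $h$ they are defined by the limit $I\uparrow\mathbb Z$, see Appendix B. Momentum and energy correspond to $h=\lambda$ and $h=\lambda^2/2$. The stretch is also conserved, with current $-b_x$. We denote by $\mathcal D$ the space of centred densities $\mathfrak q_0(h)+\alpha r_0-\text{mean}$, and we centre their currents as well.

### 2.2 Drude weights and Onsager matrix

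Let $\mathbb E_k$ be the conditional expectation given the sites $[-k,k]$, and let $X_x$ be the translate of an observable $X$. We call $X$ *quasi-local* if, for every $p<\infty$, it is in $L^p$ and $\|X-\mathbb E_kX\|_p$ decays faster than any power of $k$. Such observables form an algebra $\mathcal A$, on which we set

$$
[X]=\|X\|_4+\sum_{k\ge0}(1+k)^3\|X-\mathbb E_kX\|_4,\qquad \langle X,Y\rangle=\sum_x{\rm Cov}(X_x,Y_0). \tag{2.3}
$$

The scalar product defines a Hilbert space $\mathcal H$ with norm $\|\cdot\|$. Constants and lattice gradients vanish in $\mathcal H$, and we write $\simeq$ for equality there. The dynamics acts on $\mathcal H$ by a unitary group $U_t$, which fixes $\mathcal D$. With $I_tX=\int_0^tU_sX\,ds$, we have (Appendix A)

$$
\|I_tX\|^2=\lim_{N\to\infty}\frac1N{\rm Var}\int_0^tds\sum_{x=1}^NX_x(s). \tag{2.4}
$$

As in [2, section 2.2], the Drude weights and the Onsager matrix are the coefficients in

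$$
\int_0^t\!\!\int_0^t ds\,ds'\,\langle U_s\mathfrak j(h_1),U_{s'}\mathfrak j(h_2)\rangle=D(h_1,h_2)\,t^2+\mathfrak L(h_1,h_2)\,t+o(t). \tag{2.5}
$$

Thus $\mathfrak L$ is the Green–Kubo integral, with the Drude weight subtracted, in the Cesàro sense. The existence of this expansion is part of what must be proved.

### 2.3 Bilocal observables

For centred $X,Y\in\mathcal A$ and a finitely supported function $k$, let $B(k;X,Y)=\sum_xk(x)X_0Y_x$. We need two static facts. The first is

$$
\|B(k;X,Y)\|\le C\|k\|_{\ell^2}[X][Y]. \tag{2.6}
$$

The second concerns $k(x)=\kappa(x/t)$ and $k'(x)=\kappa'(x/t)$, where the two functions $\kappa,\kappa'$ are bounded, piecewise continuous and compactly supported:

$$
\begin{aligned}
\lim_{t\to\infty}\frac1t\langle B(k;X,Y),B(k';X',Y')\rangle
={}&\langle X,X'\rangle\langle Y,Y'\rangle\int\kappa(\xi)\kappa'(\xi)\,d\xi\\
&+\langle X,Y'\rangle\langle Y,X'\rangle\int\kappa(\xi)\kappa'(-\xi)\,d\xi .
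\end{aligned}\tag{2.7}
$$

To prove them, write the scalar product as

$$\sum_{x,y}k(x)k'(y)\big(G_1(x-y)+G_2(x+y)+G_3(x,y)\big).$$

The functions $G_1,G_2$ come from the two pairings. They are convolutions of covariances, and their sums are the two coefficients in (2.7). The function $G_3$ is the fourth cumulant summed over one position.

All three have $\ell^1$ norm at most $C[X][Y][X'][Y']$. Indeed, expand each observable in the increments $\mathbb E_kX-\mathbb E_{k-1}X$. A joint cumulant of increments of ranges $k_i$ vanishes unless their supports form a connected set, which leaves at most $C\prod_i(1+k_i)^3$ relative positions. Young's inequality now gives (2.6), and dominated convergence gives (2.7).

Now let $X,Y\in\mathcal D$ have currents $J,K$. Summation by parts gives, up to lattice gradients,

$$
\dot B(k;X,Y)\simeq\sum_x\nabla k(x)\,(X_0K_x-J_1Y_x),\qquad\nabla k(x)=k(x)-k(x-1). \tag{2.8}
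$$

A unit jump of $k$ between $0$ and $1$ therefore produces the $T\bar T$ operator

$$
O(X\otimes Y)=X_{-1}K_0-J_0Y_0, \tag{2.9}
$$

which we extend linearly to tensors.

Take $k(x)=1_{x>0}(1-x/t)_+$ with $t\ge1$. Then $\|k\|_{\ell^2}\le\sqrt t$, while $\nabla k-\delta_{x,1}$ is bounded by $1/t$ and supported on at most $t+1$ sites. Integrating (2.8) over $[0,t]$ and using (2.6), we find

$$
\|I_tO(X\otimes Y)\|\le C\sqrt t\,([X]+[J])([Y]+[K]). \tag{2.10}
$$

Averaging (2.8) with the same $k$ and letting $t\to\infty$ gives $\mathbb E\,O(X\otimes Y)=0$. This is Zamolodchikov's factorisation [15].

## 3 Quasiparticles, angle variables, and an exact identity for the currents

### 3.1 Quasiparticles in the thermal state

The scattering kernel is $T(\lambda,\mu)=2\log|\lambda-\mu|$, which we also view as an integral operator. We use the following known facts [17, 18]. With $D_{-P}$ the parabolic cylinder function, the occupation function

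$$n(\lambda)=\big(\sqrt{2\pi}\,\Gamma(P)\,|D_{-P}(i\lambda)|^2\big)^{-1}$$

is positive and analytic in $(\lambda,P)$. It has mass $P$ and Gaussian decay, as do its derivatives, and it solves

$$
\log n=-\lambda^2/2+Tn-\log\big(\sqrt{2\pi}\,\Gamma(P)\big). \tag{3.1}
$$

The eigenvalue density of $L$ is $\rho=\partial_Pn$, that is, $\mathbb E\,\mathfrak q_0(h)=\rho(h):=\int\rho h$.

Differentiating (3.1) in $P$ and in $\lambda$, we obtain

$$
\sigma:=\frac\rho n,\qquad v:=-\frac{\partial_\lambda n}{\rho},\qquad(1-Tn)\sigma=\nu,\qquad(1-Tn)(\sigma v)=\lambda. \tag{3.2}
$$

Appendix B shows that $\sigma\ge c>0$. Hence $\sigma$, $1/\sigma$ and $v$ belong to $\mathcal G$.

By (3.2), the operator $1-Tn$ is singular when $\nu=0$, so we use a projected dressing. For $\phi\in L^2(n)$, let $F\phi$ be the solution of

$$
(1-Tn)F\phi=\phi+\text{const},\qquad\int nF\phi=0. \tag{3.3}
$$

The operator $Tn$ is Hilbert–Schmidt on $L^2(n)$, and $-T$ is a positive kernel on densities of zero mass. Hence the solution exists and is unique, and $F$ is bounded and symmetric on $L^2(n)$. Integrating (3.3) against $\rho$ shows that the constant is $-\rho(\phi)$.

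The operator $F$ preserves $\mathcal G$. Indeed, the derivative of $TnF\phi$ is a multiple of the Hilbert transform of $nF\phi$, so by induction both lie in every Sobolev space.

Writing $F\phi=\phi-\rho(\phi)+TnF\phi$ and using the symmetry of $F$, we get

$$
F=1+\mathcal Tn,\qquad\mathcal T=FT-\sigma\otimes1, \tag{3.4}
$$

where $(\phi\otimes\chi)(\lambda,\mu)=\phi(\lambda)\chi(\mu)$. The kernel $\mathcal T$ is symmetric, and $|\mathcal T-T|\le C\log(2+|\lambda|)\log(2+|\mu|)$ by the Cauchy–Schwarz inequality. When $\nu\neq0$, the usual GHD quantities are

$$
h^{\rm dr}=Fh+\frac{\rho(h)}\nu\sigma,\quad T^{\rm dr}=\mathcal T+\frac{\sigma\otimes\sigma}\nu,\quad\rho_{\rm p}=\frac\rho\nu,\quad\rho_{\rm s}=\frac\sigma\nu,\quad v^{\rm eff}=\nu v. \tag{3.5}
$$

To the density $X=\mathfrak q_0(h)+\alpha r_0-\text{mean}$ we associate the *mode function* $\widetilde X=Fh-\alpha\sigma$. The static covariance is

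$$
\langle X,Y\rangle=\int\rho\,\widetilde X\,\widetilde Y. \tag{3.6}
$$

This formula is due to Spohn [19]. Appendix C gives a proof valid for all $P$.

The map $X\mapsto\widetilde X$ is a bijection from $\mathcal D$ onto $\mathcal G$. The density with mode function $\sigma g$ is

$$
X^g=\mathfrak q_0(h_g)-\rho(g)\,r_0-\text{mean},\qquad h_g=\sigma g-T(\rho g), \tag{3.7}
$$

because $Fh_g=\sigma g-\rho(g)\sigma$. We write $J^g$ for its current, and define an operator $A$ on $\mathcal D$ by $AX^g=X^{vg}$.

### 3.2 Angle variables are bilocal

In this subsection we consider the open chain on $[1,N]$, with $a_0=a_N=0$. Its Lax matrix has eigenvalues $\lambda_k$ and normalised eigenvectors $\psi_k$. We view $\mathfrak q_x$ and $\mathfrak j_x$ as signed measures in $\lambda$, with $\mathfrak j_1=\mathfrak j_{N+1}=0$. For a kernel $\varphi$ and two measures we write $\varphi(m,m')=\iint\varphi\,dm\,dm'$.

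Fix $g\in\mathcal G$ and define

$$
f(\lambda,\mu)=(g(\lambda)-g(\mu))\log|\lambda-\mu|,\qquad\Lambda=\sum_kg(\lambda_k)\log\Big|\frac{\psi_k(N)}{\psi_k(1)}\Big|. \tag{3.8}
$$

From $\dot\psi_k=M\psi_k$ we have $\dot\psi_k(1)=-\frac12(\lambda_k-b_1)\psi_k(1)$ and $\dot\psi_k(N)=\frac12(\lambda_k-b_N)\psi_k(N)$. This gives Moser's evolution [14],

$$
\dot\Lambda={\rm tr}\,Lg(L)-\tfrac12(b_1+b_N)\,{\rm tr}\,g(L). \tag{3.9}
$$

For an antisymmetric kernel $\varphi$ and a sequence of measures $m_0=0,m_1,\dots,m_N$, let

$$
\mathcal B_\varphi[m]=\sum_{x=1}^N\varphi(m_x,m_{x-1})+\frac12\sum_{x=1}^{N-1}r_x\,(m_N-2m_x)(g).
$$

By antisymmetry, this is a bilocal expression in the stretches and the increments $m_x-m_{x-1}$. We use it for two sequences: the eigenvalue counting measures $\mathsf N_x$ of $L_{[1,x]}$, and the partial charges $\mathsf Q_x=\sum_{y\le x}\mathfrak q_y$.

For the first sequence we claim that

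$$
\Lambda=\mathcal B_f[\mathsf N]. \tag{3.10}
$$

Let $p_x(\lambda)=\det(\lambda-L_{[1,x]})$, with $p_0=1$, and let $\ell_x=\int g\log|p_{x-1}|\,d\mathsf N_x$. This is finite by strict interlacing, and $\ell_1=0$. Since $\psi_k(N)/\psi_k(1)=p_{N-1}(\lambda_k)/(a_1\cdots a_{N-1})$, we have

$$\Lambda=\ell_N+\tfrac12\mathsf N_N(g)\sum_{x<N}r_x .$$

At a zero $\mu$ of $p_{x-1}$, the three-term recurrence reduces to $p_x(\mu)=-a_{x-1}^2p_{x-2}(\mu)$, as in Schur's classical evaluation of resultants. Therefore, for $x\ge2$,

$$
f(\mathsf N_x,\mathsf N_{x-1})=\ell_x-\int g\log|p_x|\,d\mathsf N_{x-1}=\ell_x-\ell_{x-1}+r_{x-1}\mathsf N_{x-1}(g).
$$

Summing over $x$ proves (3.10).

For the second sequence, $\dot{\mathsf Q}_x=-\mathfrak j_{x+1}$. Summation by parts gives

$$
\begin{aligned}
\frac d{dt}\sum_x\varphi(\mathsf Q_x,\mathsf Q_{x-1})&=\sum_x\varphi(\mathfrak j_x,\mathfrak q_{x-1}+\mathfrak q_x),\\
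\frac d{dt}\sum_{x<N}r_x\mathsf Q_x(g)&=b_N\,{\rm tr}\,g(L)-\sum_x\big(b_x\mathfrak q_x(g)+r_{x-1}\mathfrak j_x(g)\big).
\end{aligned}
$$

We combine these with (3.9) and $\sum_{x<N}\dot r_x=b_N-b_1$. The boundary terms cancel, and

$$
\frac d{dt}\big(\Lambda-\mathcal B_\varphi[\mathsf Q]\big)=\sum_{x=1}^N\Theta_x^\varphi, \tag{3.11}
$$

where

$$
\Theta^\varphi_x=\mathfrak q_x(\lambda g)-b_x\mathfrak q_x(g)-r_{x-1}\mathfrak j_x(g)-\varphi(\mathfrak j_x,\mathfrak q_{x-1}+\mathfrak q_x).
$$

Finally, set $w_x=\mathsf N_x-\mathsf Q_x$, so that $w_0=w_N=0$. Expanding and using antisymmetry, we find

$$
\mathcal B_\varphi[\mathsf N]-\mathcal B_\varphi[\mathsf Q]=\sum_{x=1}^{N-1}u_x^\varphi,\qquad u^\varphi_x=\varphi(w_x,\,w_{x-1}-\mathfrak q_x-\mathfrak q_{x+1})-r_xw_x(g). \tag{3.12}
$$

Taking $\varphi=f$ in (3.11) and (3.12), and using (3.10), we arrive at the announced identity. *For every $N$ and every configuration of the open chain,*

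$$
\sum_x\Theta^f_x=\frac d{dt}\sum_xu^f_x. \tag{3.13}
$$

The measure $w_x$ records the effect of cutting one bond. Since the eigenvectors are localised in the thermal state, it depends essentially on the sites near $x$ only. Appendix D deduces from this that, *in the infinite chain, $\Theta=\Theta^f_0$ satisfies*

$$
\mathbb E\,\Theta=0,\qquad\sup_t\|I_t\Theta\|<\infty. \tag{3.14}
$$

### 3.3 The Euler scale

The kernel $f$ has infinite rank, so we first extend $O$ to such kernels. Let $e_s(\lambda)=(1+\lambda^2)^de^{is\lambda}$, where the integer $d$ is large enough for the functions at hand. Define

$$
|\varphi|_\alpha=\iint|\hat\varphi(s,s')|\,(1+|s|+|s'|)^\alpha\,ds\,ds'\quad\text{for}\quad\varphi=\iint\hat\varphi(s,s')\,e_s\otimes e_{s'}\,ds\,ds'.
$$

Appendix B shows that $[\mathfrak q_0(e_s)]+[\mathfrak j_0(e_s)]\le C(1+|s|)^{1/4}$. By superposition, $O$ is then defined on the tensor $(\mathfrak q\otimes\mathfrak q)(\varphi)$, with both factors centred. It has zero mean, and (2.10) gives

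$$
\|I_tO((\mathfrak q\otimes\mathfrak q)(\varphi))\|\le C\sqrt t\,|\varphi|_{1/2}. \tag{3.15}
$$

By (D.1) below, $|f|_{1/2}$ is finite.

We now write each factor in $\Theta$ as its mean plus a fluctuation. By (2.9), the part quadratic in the fluctuations is exactly $-O(\mathsf t_g)$, where

$$
\mathsf t_g=r\otimes\mathfrak q(g)-(\mathfrak q\otimes\mathfrak q)(f). \tag{3.16}
$$

Since $\nu g+2f(\cdot,\rho)=h_g$, the constant part is $\rho(\lambda g)-\mathbb E\,\mathfrak j_0(h_g)$. It vanishes, because $\Theta$ and $O$ have zero mean. On the other hand, (3.2) gives $\rho(vh_g)=\rho(\lambda g)$. Every $h\in\mathcal G$ is some $h_g$ plus a constant, and $\mathfrak j_0(1)=\rho(v)=0$. Hence $\mathbb E\,\mathfrak j_0(h)=\rho(vh)$, which is the known formula for the mean currents [20].

Up to gradients, the linear part is therefore

$$
\mathfrak q_0\big(\lambda g-2f(\rho v,\cdot)\big)-\rho(vg)\,r_0-\mathfrak j_0(h_g)-\rho(g)\,b_0 .
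$$

Since $T(\rho v)=\sigma v-\lambda$, we have $\lambda g-2f(\rho v,\cdot)=h_{vg}$. By (3.7), the linear part is thus $X^{vg}-J^g$ in $\mathcal H$. We have shown that

$$
\hat J^g:=J^g-AX^g\simeq-O(\mathsf t_g)-\Theta . \tag{3.17}
$$

In particular $\|I_t\hat J^g\|\le C\sqrt t$ for $t\ge1$. For $Y\in\mathcal D$ we have $t\langle Y,\hat J^g\rangle=\langle Y,I_t\hat J^g\rangle$, so $\hat J^g$ is orthogonal to $\mathcal D$. Consequently

$$
\|I_tJ^g\|^2=t^2\|AX^g\|^2+\|I_t\hat J^g\|^2. \tag{3.18}
$$

This identifies $A$ as the flux Jacobian and gives the Drude weights.

## 4 Onsager matrix

We can now state the main result.

**Theorem.** *Let $P>0$ and $h_1,h_2\in\mathcal G$, and set $g_i=Fh_i/\sigma$. Then the expansion (2.5) holds, with $D(h_1,h_2)=\int\rho\,v^2\,Fh_1\,Fh_2$ and*

$$
\boxed{\ \mathfrak L(h_1,h_2)=\frac12\iint d\lambda\,d\mu\;\rho(\lambda)\rho(\mu)\,|\Delta v|\;\mathcal T(\lambda,\mu)^2\;\Delta g_1\,\Delta g_2 .\ } \tag{4.1}
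$$

*Moreover, $0<\mathfrak L(h,h)<\infty$ for every non-constant $h\in\mathcal G$.*

By polarisation we may take $h_1=h_2=h$. For $g=Fh/\sigma$ we have $\rho(g)=0$ and $J^g\simeq\mathfrak j_0(h)$. By (3.14), (3.17) and (3.18), it remains to compute the limit of $\|I_tO(\mathsf t_g)\|^2/t$. We do this in three steps.

### 4.1 Currents inside bilocal observables

We first show that, inside a slowly varying bilocal observable, a current may be replaced by its conserved part. Let $X,Y\in\mathcal D$ have currents $J,K$, and let $\hat J=J-AX$. Let $k_s(x)=\kappa(x/t,s/t)$, with $\kappa$ smooth and compactly supported. Then

$$
\Big\|\frac1t\int_0^tds\,U_sB(k_s;\hat J,Y)\Big\|=o(\sqrt t). \tag{4.2}
$$

By symmetry the same holds with the two arguments exchanged.

To prove it, fix $\delta>0$ and $S\ge1$. Choose a centred, bounded, Lipschitz local function $Z$ with $\|\hat J-Z\|\le\delta$, and set

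$$
W=-\int_0^S(1-s/S)Z(s)\,ds,\qquad E=\hat J-\dot W=\hat J-Z+\frac1S\int_0^SZ(s)\,ds.
$$

Both observables are centred, and quasi-local by Appendix A. The bound following (3.17) gives $\|E\|\le2\delta+CS^{-1/2}$.

By (2.6), (2.7) and dominated convergence, $E$ contributes at most $(C\|E\|+o(1))\sqrt t$ to (4.2), with $C$ independent of $E$. For $\dot W$ we write

$$
U_sB(k_s;\dot W,Y)=\frac d{ds}U_sB(k_s;W,Y)-U_sB(\partial_sk_s;W,Y)-U_sB(\nabla k_s;W,K).
$$

By (2.6), each term on the right integrates to $O(\sqrt t)$, so $\dot W$ contributes $O(t^{-1/2})$. Letting $\delta\to0$ and $S\to\infty$ proves (4.2).

### 4.2 Green–Kubo integral of a bilinear operator

We identify a finite-rank tensor $\mathsf t\in\mathcal D\otimes\mathcal D$ with its mode function $\mathsf t(\lambda,\mu)$. We shall show that

$$
\lim_{t\to\infty}\frac1t\|I_tO(\mathsf t)\|^2=\frac12\iint\rho(\lambda)\rho(\mu)\,|\Delta v|\,\big(\mathsf t(\lambda,\mu)-\mathsf t(\mu,\lambda)\big)^2. \tag{4.3}
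$$

Let $\kappa(\xi)$ take values in a finite-dimensional space of tensors, and let $B_t[\kappa]$ be the bilocal observable with kernel $\kappa(x/t)$. Equations (2.7) and (3.6) give

$$
\lim_{t\to\infty}\frac1t\|B_t[\kappa]\|^2=\frac12\big\|\kappa(\xi;\lambda,\mu)+\kappa(-\xi;\mu,\lambda)\big\|_*^2\le2\|\kappa\|_*^2, \tag{4.4}
$$

where $\|\cdot\|_*$ is the norm of $L^2(d\xi\otimes\rho\otimes\rho)$.

We choose a kernel made of a fixed jump, which produces $O(\mathsf t)$, and a smooth step that moves with the relative velocity $\mathsf v=v(\mu)-v(\lambda)$. To keep the rank finite, we discretise this velocity.

Let $\vartheta$ be smooth and equal to $1_{\xi>0}$ outside a compact set, and let $\epsilon=\|\vartheta-1_{\xi>0}\|_{L^2}$. Take a finite partition of unity $\chi_\alpha\in\mathcal G$ and real numbers $v_\alpha$. Set $\mathsf v_{\alpha\beta}=v_\beta-v_\alpha$ and $\mathsf t_{\alpha\beta}=\chi_\alpha(\lambda)\chi_\beta(\mu)\,\mathsf t$. By making the partition fine on a large interval, we can make

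$$
\delta^2=\sum_{\alpha,\beta}\iint\rho(\lambda)\rho(\mu)\,\chi_\alpha(\lambda)\chi_\beta(\mu)\,\mathsf t^2\,(\mathsf v-\mathsf v_{\alpha\beta})^2
$$

as small as we wish. For $\tau\in[0,1]$, define the compactly supported kernel

$$
\kappa_\tau(\xi)=\sum_{\alpha,\beta}\big(1_{\xi>0}-\vartheta(\xi+(1-\tau)\mathsf v_{\alpha\beta})\big)\,\mathsf t_{\alpha\beta}.
$$

We differentiate $U_sB_t[\kappa_{s/t}]$ in $s$ using (2.8). The jump gives $O(\mathsf t)$. In the smooth part we replace $\nabla$ by $t^{-1}\partial_\xi$ and $J_1$ by $J_0$. This changes the kernels by $O(t^{-3/2})$ in $\ell^2$, which is negligible by (2.6). By (4.2) we may then replace the currents $J,K$ by $AX,AY$, and $1\otimes A-A\otimes1$ is multiplication by $\mathsf v$. After integration over $s$, this gives

$$
I_tO(\mathsf t)=U_tB_t[\kappa_1]-B_t[\kappa_0]+\int_0^1d\tau\,U_{\tau t}B_t[\mathsf R_\tau]+o(\sqrt t), \tag{4.5}
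$$

with

$$
\mathsf R_\tau=\sum_{\alpha,\beta}(\mathsf v-\mathsf v_{\alpha\beta})\,\vartheta'(\xi+(1-\tau)\mathsf v_{\alpha\beta})\,\mathsf t_{\alpha\beta}.
$$

Let $\bar\kappa=(1_{\xi>0}-1_{\xi+\mathsf v>0})\,\mathsf t$. We use Jensen's inequality with the weights $\chi_\alpha\chi_\beta$, together with $\|\vartheta(\cdot+y)-\vartheta\|_{L^2}\le|y|\,\|\vartheta'\|_{L^2}$. This yields

$$
\|\kappa_1\|_*\le C\epsilon,\qquad\|\mathsf R_\tau\|_*\le\delta\|\vartheta'\|_{L^2},\qquad\|\kappa_0-\bar\kappa\|_*\le C\epsilon+\delta\|\vartheta'\|_{L^2},
$$

where $C$ depends on $\mathsf t$ only.

We now let $t\to\infty$, then $\delta\to0$, then $\epsilon\to0$. By (4.4), only $B_t[\kappa_0]$ survives in (4.5), and the limit is the middle expression of (4.4) evaluated on $\bar\kappa$. Since, almost everywhere,

$$
\bar\kappa(\xi;\lambda,\mu)+\bar\kappa(-\xi;\mu,\lambda)=(1_{\xi>0}-1_{\xi+\mathsf v>0})\big(\mathsf t(\lambda,\mu)-\mathsf t(\mu,\lambda)\big),
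$$

the integral over $\xi$ gives the factor $|\mathsf v|$. This proves (4.3).

The result extends to $\mathsf t_g$. Indeed, finite-rank kernels are dense for $|\cdot|_{1/2}$, and (3.15) is uniform in $t$. The right-hand side of (4.3) is also continuous for this norm, because $|Fe_s(\lambda)|\le C(1+\lambda^2)^d$ uniformly in $s$.

### 4.3 The dressed kernel

As a kernel, $2f=gT-Tg$. The mode function of $\mathsf t_g$ therefore satisfies

$$
\mathsf t_g-\mathsf t_g^{\rm T}=Fg\otimes\sigma-\sigma\otimes Fg-F(gT-Tg)F^{\rm T},
$$

where the superscript ${\rm T}$ denotes transposition of kernels. By (3.4), $FT=\mathcal T+\sigma\otimes1$ and $TF^{\rm T}=\mathcal T+1\otimes\sigma$. Hence

$$
F(gT-Tg)F^{\rm T}=(1+\mathcal Tn)g\mathcal T-\mathcal Tg(1+n\mathcal T)+Fg\otimes\sigma-\sigma\otimes Fg .
$$

The two terms $\mathcal Tng\mathcal T$ cancel, and we are left with

$$
\mathsf t_g-\mathsf t_g^{\rm T}=-\Delta g\;\mathcal T. \tag{4.6}
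$$

Inserting this in (4.3) gives (4.1).

The integral converges because $\rho$ has Gaussian decay. To see that it is positive, let $h$ be non-constant. Then $g\ne0$ and $\rho(g)=0$, so $g$ is non-constant. The function $v$ is analytic and non-constant, so there is an interval on which neither $g'$ nor $v'$ vanishes. Near the diagonal, $\mathcal T$ diverges logarithmically. The integrand is therefore positive on an open set, which completes the proof of the theorem.

### 4.4 The Toda fluid

The currents (2.2) count transport along the particle labels, whereas (1.1) refers to transport in physical space. Let $y_x$ be the particle positions, with $y_{x+1}-y_x=r_x$. The total physical current is the time derivative of $\sum_xy_x\mathfrak q_x(h)$ (see also [13]). Per particle, it is

$$
\mathfrak j^{\rm fl}(h)=b_0\mathfrak q_0(h)+r_{-1}\mathfrak j_0(h)\simeq O(r\otimes\mathfrak q(h))+\nu\,\mathfrak j_0(h)+\rho(h)b_0+\rho(vh)r_0. \tag{4.7}
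$$

By (3.17), its non-conserved part is $O(r\otimes\mathfrak q(h)-\nu\mathsf t_g)-\nu\Theta$, with $g=Fh/\sigma$. By (4.6), this tensor minus its transpose has mode function $\Delta g\,(\sigma\otimes\sigma+\nu\mathcal T)$. Applying (4.3), we conclude that *for every $P>0$ the physical currents have an expansion of the form (2.5), with Onsager matrix per particle*

$$
\mathfrak L^{\rm fl}(h_1,h_2)=\frac12\iint\rho(\lambda)\rho(\mu)\,|\Delta v|\,\big(\sigma(\lambda)\sigma(\mu)+\nu\mathcal T(\lambda,\mu)\big)^2\Delta g_1\,\Delta g_2. \tag{4.8}
$$

If $\nu\ne0$, we divide by the length per particle $|\nu|$ and use (3.5), which gives $\Delta[h^{\rm dr}/\rho_{\rm s}]=\nu\Delta g$. *The result is exactly (1.1).*

**Remarks:**

1. **Absence of noise.** By (3.14), (3.17) and (4.5), for any $\delta>0$ and large $t$, the vector $I_t\hat J^g$ lies within $\delta\sqrt t$ of a bilocal observable built from the densities at time zero. This proves, for the total currents of the Toda lattice, the saturation of the quadratic bound and the absence of noise argued for in [5–8].

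2. **Zero mean stretch.** At $\nu=0$ the dressed quantities in (1.1) are undefined, and the dynamics near this point was raised as an open problem in [19]. Formulae (4.1) and (4.8) hold there and are finite.

3. **Temperature.** At inverse temperature $\beta$, one rescales $a$, $b$ and time, which shifts $r_x$ by $\log\beta$. Formula (4.1) is only rescaled. In (4.7) the shift adds a multiple of $\mathfrak j_0(h)$, so $\nu$ in (4.8) becomes the new mean stretch.

4. **Momentum.** For $h=\lambda$, (3.2) gives $g=v$. The coefficient is $\frac12\iint\rho(\lambda)\rho(\mu)|\Delta v|^3\mathcal T^2$, with $v=-\partial_\lambda n/\partial_Pn$.

## 5 Conclusion

We have derived the Onsager matrix of the Toda lattice from Newton's equations, in every thermal state. In [2], only two-particle-hole processes contribute because of the conjectured pole structure of the form factors. Here the corresponding truncation follows from the identity (3.13), which is exactly quadratic.

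Several questions remain open. We have not proved the pointwise decay of the current correlation, nor a Navier–Stokes equation away from equilibrium, where long-range correlations are expected to modify it [7]. The identity (3.13) does not depend on the state, so the method should reach generalized Gibbs ensembles once the estimates of the appendices are available for them. For quantum chains, the first missing ingredient is an operator analogue of (3.13).

## A Dynamics of the infinite chain

The argument is standard; see [21] and, for the Toda lattice, [10].

Solve (2.1) on the ring $[-k,k]$ with the given initial data. This flow preserves the product measure. The supremum of $|b_x|+a_x^2$ over $|t|\le S$ is at most its initial value plus the integral of the modulus of its derivative. It therefore has all moments bounded uniformly in $k$ and $x$. Hence, outside an event of probability $O(k^{-\infty})$, all the variables on the rings of index $k$ and $k+1$ stay below $\sqrt k$.

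The equations for $(b,a^2)$ are quadratic and couple nearest neighbours. Iterating their integral form $l=\lfloor k/3\rfloor$ times bounds the difference of the two solutions on $[-k/2,k/2]$ by $C\sqrt k\,(CS\sqrt k)^l/l!$. The solutions thus converge almost surely, and in every $L^p$ faster than any power of $k$. The limit solves (2.1) and preserves the state. The same comparison shows that it is a group and commutes with translations.

It follows that $Z(t)\in\mathcal A$, locally uniformly in $t$, whenever $Z$ is a polynomial or a bounded Lipschitz function of finitely many $(b_x,a_x^2)$. The Lipschitz functions are dense in $\mathcal A$ for $[\cdot]$. Moreover, $N^{-1}{\rm Var}\sum_{x=1}^NX_x(t)$ is independent of $t$ and at most $C[X]^2$.

By density, the evolution extends to a strongly continuous unitary group on $\mathcal H$. The squared norm of any linear combination or time integral of vectors $U_tX$ is the limit of the corresponding variance per site. This gives (2.4), and shows that $\dot X=Y$, with $X,Y\in\mathcal A$, implies $U_tX-X=I_tY$.

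## B Localisation of the Lax matrix

Localisation for such matrices is well known [22]. We include a short proof in order to have constants that are uniform in the interval.

Let $G_I=(\lambda-L_I)^{-1}$, with $I$ finite and $\lambda$ real. We use two standard facts [23], both valid with all other entries fixed. First, the average of $|G_I(x,y)|^{1/2}$ over $b_x,b_y$ is at most an absolute constant $C_0$. Second, averaging over $b_x$ gives, for any $\Phi\ge0$,

$$
\mathbb E_{b_x}\sum_k\psi_k(x)^2\Phi(\lambda_k)\le\int\Phi(\lambda)\,d\lambda. \tag{B.1}
$$

For bonds $x\le l_1<\dots<l_m<y$, the resolvent identity gives

$$
G_I(x,y)=G_I(x,l_1)\,a_{l_1}\,G_{>l_1}(l_1+1,l_2)\,a_{l_2}\cdots G_{>l_m}(l_m+1,y),
$$

where $G_{>l}$ refers to the sites of $I$ beyond $l$. Condition on the $a$'s, choose the bonds with $C_0a_l^{1/2}<1$, and average the factors from left to right. This yields

$$
\mathbb E|G_I(x,y)|^{1/2}\le C_0\,\zeta^{\,y-x},\qquad\zeta=\mathbb E\min(1,C_0a_0^{1/2})<1. \tag{B.2}
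$$

*Positivity of $\sigma$.* We have $|G_{[1,N]}(1,N)|=a_1\cdots a_{N-1}/|p_N(\lambda)|$. Apply Jensen's inequality to (B.2), and bound $\log|\lambda-\cdot|$ by $\log|\lambda+i\eta-\cdot|$. Letting $N\to\infty$ and then $\eta\to0$ gives $\sigma=\nu+T\rho\ge4\log(1/\zeta)$.

*Eigenvectors.* For $y>x$ we have $\psi_k(y)=\psi_k(x)\,a_xG_{>x}(x+1,y)$, evaluated at $\lambda_k$. By (B.1) and (B.2),

$$\mathbb E\sum_{|\lambda_k|\le R}|\psi_k(x)|^{3/2}|\psi_k(y)|^{1/2}\le CR\,\zeta^{y-x}.$$

Also $\sum_k|\psi_k(x)|^{1/2}|\psi_k(y)|^{3/2}\le1$ and $\sum_{|\lambda_k|>R}\psi_k(x)^2\le(L_I^2)_{xx}/R^2$. The Cauchy–Schwarz inequality, with $R=\zeta^{-(y-x)/2}$, then gives

$$
\mathbb E\sup_s|(e^{isL_I})_{xy}|\le\mathbb E\sum_k|\psi_k(x)\psi_k(y)|\le Ce^{-c|x-y|}. \tag{B.3}
$$

Since the supremum is at most $1$, it decays exponentially in every $L^p$.

*Locality.* For intervals $I'\subset I$, sites $x,y\in I'$, $l\in I$, and any $p<\infty$ and $\epsilon\in(0,1]$, we obtain

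$$
\|e_s(L_I)_{xy}\|_p\le C,\qquad\|e_s(L_I)_{xy}-e_s(L_{I'})_{xy}\|_p\le C(1+|s|)^\epsilon e^{-c\,{\rm dist}(x,I\setminus I')}, \tag{B.4}
$$

$$
\|\partial_{b_l}e_s(L_I)_{xy}\|_p\le C(1+|s|)\,e^{-c|x-l|}. \tag{B.5}
$$

For $d=0$, Duhamel's formula and (B.3) give (B.5), as well as the difference bound with $\epsilon=1$. Interpolating with the trivial bound gives smaller $\epsilon$. The factor $(1+L_I^2)^d$ is a band matrix whose entries are local polynomials, so Hölder's inequality gives the case of general $d$.

Any $h\in\mathcal G$ equals $\int\hat h(s)e_s\,ds$, with $\int|\hat h|(1+|s|)^2ds<\infty$ for $d$ large. By (B.4), the observables (2.2) exist as $I\uparrow\mathbb Z$, belong to $\mathcal A$, and obey the bound used in section 3.3.

On functions of $L_{[l,l']}$, the generator of (2.1) is that of the open chain plus

$$
a_{l-1}^2\partial_{b_l}-a_{l'}^2\partial_{b_{l'}}. \tag{B.6}
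$$

Applied to $h(L_I)_{xx}$, these terms vanish as $I\uparrow\mathbb Z$ by (B.5). This proves the continuity equation in (2.2).

## C A proof of the covariance formula (3.6)

We follow the comparison with $\beta$-ensembles of [17, 19, 24], starting with polynomials. Let $C^\sharp(h_1,h_2)=\int_0^P\langle\mathfrak q(h_1),\mathfrak q(h_2)\rangle_{P'}\,dP'$, where the subscript indicates the pressure.

Give $a_x^2$ the shape parameter $P(1-x/N)$. By the theorem of Dumitriu and Edelman [25], the eigenvalues of $L_{[1,N]}$ then have a density proportional to $\prod_{k<l}|\lambda_k-\lambda_l|^{2P/N}e^{-\sum_k\lambda_k^2/2}$.

Traces of polynomials are sums of local polynomials in independent variables. Their means and covariances, divided by $N$, are thus Riemann sums, converging to $P^{-1}\int nh$ and $P^{-1}C^\sharp$. Their third cumulants are $O(N)$.

For polynomials $\phi$ and $h$, integration by parts in the eigenvalues gives

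$$
{\rm Cov}\Big({\rm tr}(\lambda\phi-\phi')-\frac PN\sum_{k\ne l}\frac{\phi(\lambda_k)-\phi(\lambda_l)}{\lambda_k-\lambda_l},\ {\rm tr}\,h\Big)=\mathbb E\,{\rm tr}(\phi h').
$$

Dividing by $N$ and taking the limit, we get $C^\sharp(\Xi\phi,h)=\int n\phi h'$, where

$$
\Xi\phi=\lambda\phi-\phi'-2\int\frac{\phi(\lambda)-\phi(\mu)}{\lambda-\mu}\,n(\mu)\,d\mu=-(1-Tn)\frac{(n\phi)'}n .
$$

The second equality follows from $n'/n=-\lambda+Tn'$. Thus $F\Xi\phi=-(n\phi)'/n$.

The operator $\Xi$ raises the degree by one and preserves the leading coefficient. Every polynomial is therefore some $\Xi\phi$ plus a constant, with $\phi$ depending smoothly on $P$. Hence $C^\sharp(h_1,h_2)=\int m_1h_2$, where $m_i=nFh_i$.

Differentiating (3.3) in $P$ gives $(n^{-1}-T)\partial_Pm_1=\rho\,m_1/n^2+\text{const}$. Integrating against $m_2$, and using that the $m_i$ have zero mass, we find

$$
\langle\mathfrak q(h_1),\mathfrak q(h_2)\rangle=\partial_PC^\sharp(h_1,h_2)=\int\rho\,Fh_1\,Fh_2 .
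$$

In the same way, (3.2) gives $(n^{-1}-T)\partial_P\rho=\sigma^2+\partial_P\nu$. Integrating against $nFh$ and against $\rho$, we obtain

$$
\langle r,\mathfrak q(h)\rangle=-\partial_P\rho(h)=-\int\rho\,\sigma Fh,\qquad\langle r,r\rangle=-\partial_P\nu=\int\rho\,\sigma^2 .
$$

This proves (3.6) for polynomials.

For general $h\in\mathcal G$, the Gaussian and Gamma Poincaré inequalities give ${\rm Var}\,{\rm tr}\,h(L_I)\le\mathbb E\,{\rm tr}\,h'(L_I)^2$. Hence $\|\mathfrak q(h)\|^2\le\rho(h'^2)$. Choose polynomials $h_k$ with $h_k'\to h'$ in $L^2(\rho)$ and $h_k(0)=h(0)$. Then $\mathfrak q(h_k)\to\mathfrak q(h)$ in $\mathcal H$, so $Fh_k$ converges in $L^2(\rho)$. It also converges in $L^2(n)$, since $\sigma\ge c$. As $h_k\to h$ locally uniformly, the limit solves (3.3) for $h$ and equals $Fh$. This proves (3.6) in general.

## D Thermodynamic limit of the identity (3.13)

We prove (3.14). Since $f$ is not differentiable on the diagonal, we regularise it as

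$$f^\eta=\tfrac12\,\Delta g\,\log\big((\lambda-\mu)^2+\eta^2\big),\qquad 0\le\eta\le1.$$

With $\gamma=\Delta g/(\lambda-\mu)$, we have

$$
f^{\eta'}-f^\eta=\gamma(\lambda,\mu)\int_\eta^{\eta'}dy\int_0^\infty ds\;y\,e^{-ys}\sin s(\lambda-\mu).
$$

The kernels $\gamma$ and $f^1$ are smooth with polynomially bounded derivatives, so $|\gamma|_2$ and $|f^1|_2$ are finite for $d$ large. Multiplication by $e^{\pm is(\lambda-\mu)}$ only shifts the Fourier variables. Therefore

$$
|f^{\eta'}-f^\eta|_\alpha\le C\int_\eta^{\eta'}y^{-\alpha}dy,\qquad0\le\eta\le\eta'\le1,\quad0\le\alpha\le2. \tag{D.1}
$$

In particular $|f|_{1/2}<\infty$, and $\Theta\in\mathcal A$ by (B.4). From now on $\eta=N^{-8}$, so that

$$
|f^\eta|_{1/2}\le C,\qquad|f-f^\eta|_0\le CN^{-8},\qquad|f^\eta|_{33/32}\le CN^{1/4}. \tag{D.2}
$$

In the infinite chain, consider the following smooth function of $L_{[1,N]}$, which we rewrite using (3.10) and (3.12):

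$$
V=\Lambda-\mathcal B_{f^\eta}[\mathsf Q]=\sum_{x<N}u_x^{f^\eta}+\mathcal R,\qquad\mathcal R=\sum_{x\le N}(f-f^\eta)(\mathsf N_x,\mathsf N_{x-1}).
$$

By (3.11) and (B.6),

$$
\dot V=\sum_{x=1}^N\Theta_x^{f^\eta}+a_0^2\,\partial_{b_1}V-a_N^2\,\partial_{b_N}V, \tag{D.3}
$$

where the $\Theta_x^{f^\eta}$ are built on $L_{[1,N]}$. We need three estimates.

*Bulk term.* By (B.4) and (D.2), the sum in (D.3) differs from the infinite-volume sum $\sum_{x=1}^N\Theta_x$ by $O(1)$ in $L^2$.

*Variance of $V$.* We have

$$w_x(e_s)=\sum_{y\le x}\big(e_s(L_{[1,x]})_{yy}-e_s(L_{[1,N]})_{yy}\big).$$

By (B.4), the terms decay exponentially in $x-y$, so $\|w_x(e_s)\|_4\le C(1+|s|)^\epsilon$.

Now drop the terms with $y<x-k/2$, and restrict the matrices to $[x-k,x+k]$ in the others. This changes $w_x(e_s)$ by at most $C(1+|s|)^\epsilon e^{-ck}$ in $L^4$. Since $|f^\eta|_{1/2}\le C$, each $u_x^{f^\eta}$ is bounded in $L^2$ and lies within $Ce^{-ck}$ of a function of the sites $[x-k,x+k]$. The covariances of the $u_x^{f^\eta}$ thus decay exponentially, uniformly in $N$.

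Moreover $\|\mathsf N_x(e_s)\|_4\le CN$, so $\|\mathcal R\|_2\le CN^3|f-f^\eta|_0\to0$. Hence ${\rm Var}\,V\le CN$.

*Boundary terms.* Both $\Lambda$ and $\mathcal B_{f^\eta}[\mathsf Q]$ are odd under the reflection of $[1,N]$, which preserves the measure. It is therefore enough to bound $\partial_{b_N}V$.

For $x<N$, the measure $\mathsf N_x$ does not depend on $b_N$. By (B.5), the $b_N$-derivatives of $w_x(e_s)$ and $\mathfrak q_x(e_s)$ are at most $C(1+|s|)e^{-c(N-x)}$ in $L^4$. Taking $\epsilon=1/32$ for the other factor in $u_x^{f^\eta}$, we get

$$
\Big\|\partial_{b_N}\sum_xu_x^{f^\eta}\Big\|_2\le C\big(1+|f^\eta|_{33/32}\big)\le CN^{1/4}.
$$

For the remainder, let $\mu_l$ be the eigenvalues of $L_{[1,N-1]}$, which do not depend on $b_N$. Then

$$
\partial_{b_N}\mathcal R=\sum_{k,l}\psi_k(N)^2\,\partial_\lambda(f-f^\eta)(\lambda_k,\mu_l).
$$

With $\omega(z)=\log(1+z^{-2})$, direct differentiation gives

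$$|\partial_\lambda(f-f^\eta)|\le\big(|g'(\lambda)|+|\gamma(\lambda,\mu)|\big)\,\omega\big((\lambda-\mu)/\eta\big).$$

On the spectra, the prefactor is bounded by a polynomial in the operator norm of $L_{[1,N]}$, so its $L^4$ norm is at most $CN$. By Jensen's inequality and (B.1),

$$
\mathbb E\Big(\sum_k\psi_k(N)^2\,\omega\big((\lambda_k-\mu_l)/\eta\big)\Big)^4\le\eta\int\omega^4=C\eta.
$$

Summing over $l$ gives $\|\partial_{b_N}\mathcal R\|_2\le CN^2\eta^{1/4}=C$. The factors $a_0^2$ and $a_N^2$ in (D.3) are independent of $L_{[1,N]}$, so they only change the constants.

These estimates, together with stationarity, turn (D.3) into

$$
\Big\|\int_0^tds\sum_{x=1}^N\Theta_x(s)-V(t)+V(0)\Big\|_2\le C|t|N^{1/4}.
$$

Taking expectations, dividing by $N$ and letting $N\to\infty$ gives $\mathbb E\,\Theta=0$. Taking variances and using (2.4) gives $\|I_t\Theta\|^2\le4\sup_NN^{-1}{\rm Var}\,V\le C$ for all $t$. This is (3.14).

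## References

[1] O. A. Castro-Alvaredo, B. Doyon, T. Yoshimura, Phys. Rev. X 6, 041065 (2016); B. Bertini, M. Collura, J. De Nardis, M. Fagotti, Phys. Rev. Lett. 117, 207201 (2016).

[2] J. De Nardis, D. Bernard, B. Doyon, *Diffusion in generalized hydrodynamics and quasiparticle scattering*, SciPost Phys. 6, 049 (2019), arXiv:1812.00767; see also Phys. Rev. Lett. 121, 160603 (2018).

[3] S. Gopalakrishnan, D. A. Huse, V. Khemani, R. Vasseur, Phys. Rev. B 98, 220303 (2018).

[4] T. Prosen, Phys. Rev. E 89, 012142 (2014).

[5] M. Medenjak, J. De Nardis, T. Yoshimura, *Diffusion from convection*, SciPost Phys. 9, 075 (2020).

[6] B. Doyon, *Diffusion and superdiffusion from hydrodynamic projections*, J. Stat. Phys. 186, 25 (2022).

[7] F. Hübner, L. Biagetti, J. De Nardis, B. Doyon, *Diffusive hydrodynamics from long-range correlations*, Phys. Rev. Lett. 134, 187101 (2025).

[8] B. Doyon, *Hydrodynamic noise in one dimension: projected Kubo formula and how it vanishes in integrable models*, arXiv:2506.05279.

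[9] J. L. Lebowitz, J. K. Percus, J. Sykes, Phys. Rev. 171, 224 (1968); H. Spohn, Ann. Phys. 141, 353 (1982); C. Boldrighini, Yu. M. Suhov, Commun. Math. Phys. 189, 577 (1997).

[10] A. Aggarwal, *Asymptotic scattering relation for the Toda lattice*, preprint (2025); *Effective velocities in the Toda lattice*, arXiv:2503.11407.

[11] A. Aggarwal, M. Nicoletti, *Fluctuations for the Toda lattice*, arXiv:2604.14346.

[12] A. Aggarwal, M. Nicoletti, *Hydrodynamic limit of the Toda lattice*, arXiv:2611.23805.

[13] S. Chahal, A. Brollo, I. Mukherjee, A. Dhar, A. Kundu, H. Spohn, *Quasiparticle diffusion for the Toda fluid in equilibrium*, arXiv:2606.15131.

[14] J. Moser, Lecture Notes in Physics 38, 467 (1975).

[15] A. B. Zamolodchikov, arXiv:hep-th/0401146.

[16] T. Bargheer, N. Beisert, F. Loebbert, J. Phys. A 42, 285205 (2009); B. Pozsgay, Y. Jiang, G. Takács, JHEP 03 (2020) 092; E. Marchetto, A. Sfondrini, Z. Yang, Phys. Rev. Lett. 124, 100601 (2020); B. Doyon, F. Hübner, T. Yoshimura, Phys. Rev. Lett. 132, 251602 (2024).

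[17] H. Spohn, *Generalized Gibbs ensembles of the classical Toda chain*, J. Stat. Phys. 180, 4 (2020); B. Doyon, J. Math. Phys. 60, 073302 (2019).

[18] R. Allez, J.-P. Bouchaud, A. Guionnet, Phys. Rev. Lett. 109, 094102 (2012); T. K. Duy, T. Shirai, Electron. Commun. Probab. 20 (2015); G. Mazzuca, J. Math. Phys. 63, 043501 (2022); A. Guionnet, R. Memin, Electron. J. Probab. 27, no. 46 (2022).

[19] H. Spohn, *Ballistic space-time correlators of the classical Toda lattice*, arXiv:1911.10825.

[20] H. Spohn, *Collision rate ansatz for the classical Toda lattice*, Phys. Rev. E 101, 060103 (2020).

[21] O. E. Lanford, J. L. Lebowitz, E. H. Lieb, J. Stat. Phys. 16, 453 (1977).

[22] H. Kunz, B. Souillard, Commun. Math. Phys. 78, 201 (1980); J. Schenker, Commun. Math. Phys. 290, 1065 (2009).

[23] M. Aizenman, S. Molchanov, Commun. Math. Phys. 157, 245 (1993); M. Aizenman, S. Warzel, *Random Operators*, AMS (2015).

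[24] G. Mazzuca, R. Memin, arXiv:2304.10323.

[25] I. Dumitriu, A. Edelman, J. Math. Phys. 43, 5830 (2002).
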